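\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
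\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[Anticyclotomic twists over CM fields]{Non-vanishing of anticyclotomic twists of cusp forms on $\GL_2$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field and let $\pi$ be a cuspidal representation of $\GL_2(\A_K)$ of parallel even weight. We prove that the central value $L(1/2,\pi\otimes\chi)$ is non-zero for all but finitely many anticyclotomic characters $\chi$ whose conductor is a power of a fixed prime of degree one, unless the functional equation forces it to vanish. We do not assume that $\pi$ comes from the totally real subfield. In particular, the result applies to modular elliptic curves over imaginary quadratic fields, at every prime.

The proof rests on an asymptotic formula for the twisted first moment over a Galois orbit, whose main term is given by Asai $L$-values.
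\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A principle going back to Mazur \cite{Maz} and Greenberg \cite{Gre} predicts that, along a $\Z_p$-extension, the twisted central values of an $L$-function vanish only finitely often, unless a root number forces them to vanish. Through the Birch and Swinnerton-Dyer conjecture, this governs the growth of Mordell--Weil ranks in the tower. Rohrlich proved the prediction for modular forms in cyclotomic towers of $\Q$ \cite{RohC} and for CM elliptic curves in anticyclotomic towers \cite{RohA}.

Let $K$ be a CM field with maximal totally real subfield $K^+$. For cusp forms on $\GL_2$ over $K$ obtained by \emph{base change} from $K^+$, the anticyclotomic problem was solved by Vatsal \cite{Vat}, Cornut \cite{Cor} and Cornut--Vatsal \cite{CV}. Van Order \cite{VO} studied base changes with an additional cyclotomic twist. The proofs in \cite{Vat,Cor,CV} use CM points attached to a quaternion algebra over $K^+$. These points say nothing about a form that does not descend, such as the Bianchi form of a typical elliptic curve over an imaginary quadratic field.

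For such forms, the non-vanishing theorems that we know concern other families. Rohrlich \cite{RohN} finds non-vanishing twists by letting the primes in the conductor vary, and so do Radziwi\l\l{} and Yang \cite{RY} for Dirichlet twists in degree four. Kwon and Sun \cite{KS} treat conductors that are powers of a single totally split prime of $K$. As far as we know, the anticyclotomic problem has remained open. This article contains two results about it:
\begin{itemize}
\item a non-vanishing theorem with no descent hypothesis, and
\item an asymptotic formula for the first moment over a Galois orbit.
\end{itemize}

\subsection{Non-vanishing in anticyclotomic towers}

Throughout, $\pi$ is a cuspidal automorphic representation of $\GL_2(\A_K)$ of \emph{parallel even weight} $k\geq2$. By this we mean that its central character $\omega$ has finite order and that each archimedean component is unitarily induced from the characters $(z/|z|)^{k-1}$ and $(z/|z|)^{1-k}$. We say that $\pi$ is \emph{conjugate self-dual} if $\pi^c\cong\widetilde\pi$, where $c$ is complex conjugation.

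A Hecke character $\chi$ of $K$ is \emph{anticyclotomic} if it has finite order and is trivial on $\A_{K^+}^\times$. We call $\chi$ \emph{obstructed} if $\pi$ is conjugate self-dual and $\varepsilon(1/2,\pi\otimes\chi)=-1$. In that case $L(1/2,\pi\otimes\chi)=0$ by the functional equation.

\begin{theorem}\label{t:main}
Let $S$ be a finite set of primes $\fp$ of $K^+$, with distinct residue characteristics $p$, such that $K^+_\fp=\Q_p$. Then
$$L(1/2,\pi\otimes\chi)\neq0$$
for all but finitely many unobstructed anticyclotomic characters $\chi$ unramified outside $S$.
\end{theorem}

If $K$ is imaginary quadratic, $S$ can be any finite set of rational primes. The primes of $S$ may be split, inert or ramified in $K$, they may lie above $2$, and nothing is assumed about $\pi$ at these primes.

\begin{corollary}\label{c:elliptic}
Let $K$ be imaginary quadratic, and let $E/K$ be a modular elliptic curve without complex multiplication that is not $K$-isogenous to its complex conjugate. For every finite set $S$ of primes, $L(E/K,\chi,1)\neq0$ for all but finitely many ring class characters $\chi$ unramified outside $S$.
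\end{corollary}

Modularity is known for all elliptic curves over infinitely many imaginary quadratic fields, including $\Q(i)$ and $\Q(\sqrt{-3})$ \cite{CN}. For a general set of primes of $K^+$ we obtain the following.

\begin{theorem}\label{t:anyS}
Let $S$ be any non-empty finite set of primes of $K^+$. Let $\chi$ be an unobstructed anticyclotomic character unramified outside $S$, whose conductor is sufficiently divisible by every prime of $S$. Then there is an anticyclotomic character $\xi$ with the same conductor as $\chi$, and the same restriction to the torsion subgroup of the ring class group of conductor $S^\infty$, such that $L(1/2,\pi\otimes\xi)\neq0$.
\end{theorem}

\begin{remark}
We do not prove finiteness of the set of vanishing twists when $S$ contains a prime of higher local degree or two primes above the same rational prime. The weight is taken parallel because that is the case in which the Ramanujan conjecture is proved in \cite{BCGNT}.
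\end{remark}

\subsection{The first moment}

Following Rohrlich, we average over a set $\cX$ of characters which, in the setting of Theorem \ref{t:main}, consists of Galois conjugates. It has about $Q$ elements, and the $L$-functions have conductor about $Q^4$. Let $\fn$ be the part of the conductor of $\pi$ prime to $S$. If $\pi$ is not conjugate self-dual, Theorem \ref{t:moment} gives, for each fixed ideal $\fc$,
$$\frac1{|\cX|}\sum_{\xi\in\cX}\overline{\xi(\fc)}\,L(1/2,\pi\otimes\xi)=D_\pi(1,\fc)+w\,D_{\widetilde\pi}(1,\fn\bar\fc)+O\bigl((\log Q)^{-1/20}\bigr).$$
Here $|w|=1$, and $D_\pi(1,\fc)$ is an explicit multiple of the Asai value $L(1,\As\,\pi)$.

There are two difficulties. First, the off-diagonal terms lie on lattices of index about $Q$, and their trivial bound is at least as large as the main term. We gain a power of $\log Q$ because $|\lambda(\fL)|$ is smaller than $1$ on average over primes \cite{EMS}. The sieve that exploits this is modelled on Holowinsky's \cite{Hol}, which goes back to Erd\H os, Shiu and Nair--Tenenbaum. Related thin sums occur in the work of Templier \cite{Tem} and Khayutin \cite{Kha} on CM points. Second, the two main terms can cancel. As in \cite{LR} and \cite{BFKMMS}, we therefore vary $\fc$, and a strong multiplicity-one argument shows that cancellation for every $\fc$ makes $\pi$ conjugate self-dual. Our formula is an analogue, for a quadratic field in place of $\Q\times\Q$, of the second moment of twisted modular $L$-functions \cite{BM}.

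\section{Anticyclotomic families}

\subsection{Notations}

Let $d=[K^+:\Q]$, let $\cO$ and $\cO^+$ be the rings of integers of $K$ and $K^+$, and let $h$ be the class number of $K$. We write $\fL$ for primes of $K$ and $\fl,\fp$ for primes of $K^+$, and put $\cO_\fp=\cO\otimes_{\cO^+}\cO^+_\fp$. The absolute norm $N$ of an ideal is taken in the field to which the ideal belongs. The number of divisors of $\fa$ is $\tau(\fa)$. For $\alpha\in K$, $\|\alpha\|$ is the largest absolute value of a conjugate of $\alpha$.

We write $L(s,\pi)=\sum_\fa\lambda(\fa)N\fa^{-s}$, so that $\widetilde\pi$ has coefficients $\overline{\lambda(\fa)}$. Until Section \ref{s:nonvanishing}, $S$ is any non-empty finite set of primes of $K^+$. Implied constants may depend on $K$, $S$, $\pi$, and on the integer $r$ and the ideal $\fc$ introduced below.

\subsection{Automorphic input}

We use the following known results.

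\begin{theorem}\label{t:known}
\begin{enumerate}
\item \textup{\cite{BCGNT}} Every finite component of $\pi$ is tempered. In particular $|\lambda(\fa)|\leq\tau(\fa)$.
\item \textup{\cite{Hid,Rag}} There is a number field $\Q(\pi)$ such that, for every $\sigma\in\mathrm{Aut}(\C/\Q(\pi))$ and every Hecke character $\chi$ of finite order, $L(1/2,\pi\otimes\chi)=0$ if and only if $L(1/2,\pi\otimes\chi^\sigma)=0$.
\item \textup{\cite{GJ,Ram,Kri}} The adjoint lift $\Ad\,\pi$ and the Asai lift $\As\,\pi$ are isobaric automorphic representations of $\GL_3(\A_K)$ and $\GL_4(\A_{K^+})$.
\item \textup{\cite{JS,Sha}} If $\sigma,\sigma'$ are unitary cuspidal representations of general linear groups, then $L(s,\sigma\times\sigma')$ has no zero on $\mathrm{Re}\,s=1$. It has a pole at $s=1$ exactly when $\sigma'\cong\widetilde\sigma$, and that pole is simple.
\end{enumerate}
\end{theorem}

By (1), the cuspidal constituents of the lifts in (3) are unitary.

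\begin{lemma}\label{l:mean}
For $z\geq3$ we have
$$\sum_{N\fL\leq z}\frac{|\lambda(\fL)|}{N\fL}\leq\frac{17}{18}\log\log z+O(1).$$
\end{lemma}

\begin{proof}
This is the argument of \cite{EMS}. For $0\leq x\leq2$,
$$x\leq1+\tfrac12(x^2-1)-\tfrac1{18}(x^2-1)^2.$$
At an unramified prime, $a(\fL)=|\lambda(\fL)|^2-1$ is the Hecke eigenvalue of $\Ad\,\pi$. For any bounded function $b$ on primes,
$$\sum_{N\fL\leq z}b(\fL)N\fL^{-1}=\sum_\fL b(\fL)N\fL^{-1-1/\log z}+O(1).$$
At $s=1$, the function $L(s,\Ad\,\pi)$ is finite and non-zero, while $L(s,\Ad\,\pi\times\Ad\,\pi)$ has a pole. Hence the sum is $O(1)$ for $b=a$, and at least $\log\log z-O(1)$ for $b=a^2$.
\end{proof}

\subsection{The anticyclotomic logarithm}\label{ss:log}

Let $G_S$ be the ring class group of conductor $S^\infty$. It is the profinite group whose characters are the anticyclotomic characters unramified outside $S$. Put
$$U=\prod_{\fp\in S}\{u\in\cO_\fp^\times:u\bar u=1\},$$
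and fix $\delta\in K^\times$ with $\bar\delta=-\delta$. The map $\delta^{-1}\log:U\to\bigoplus_{\fp\in S}K^+_\fp$ is a local isomorphism with finite kernel.

If $\fa$ is a fractional ideal of $K$ prime to $S$ and $\fa^h=(\alpha)$, we set
$$\ell(\fa)=(h\delta)^{-1}\log(\alpha/\bar\alpha)\in\bigoplus_{\fp\in S}K^+_\fp.$$
This is well defined because $\epsilon/\bar\epsilon$ is a root of unity for every $\epsilon\in\cO^\times$. We have
\begin{equation}\label{e:kernel}
\ell(\bar\fa)=-\ell(\fa),\qquad\ell(\fa)=0\iff\fa=\bar\fa.
\end{equation}
The map $\prod_{\fp\in S}\cO_\fp^\times/(\cO^+_\fp)^\times\to G_S$ has finite kernel and cokernel, and $x\mapsto x/\bar x$ identifies its source with an open subgroup of $U$. Therefore $\ell$ extends to a continuous homomorphism on $G_S$. Its kernel is the finite torsion subgroup $\Delta$, and its image $\Gamma$ is a compact open subgroup of $\bigoplus K^+_\fp$. We fix a splitting $G_S\cong\Delta\times\Gamma$.

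Twisting $\pi$ by an anticyclotomic character preserves its weight, and does not affect whether it is conjugate self-dual. We will absorb the characters of $\Delta$ into $\pi$, so we now consider characters of $\Gamma$.

\subsection{Families and root numbers}

Fix $m_0$ with $\bigoplus\fp^{m_0}\cO^+_\fp\subset\Gamma$. For a character $\chi$ of $\Gamma$, let $m_\fp=m_\fp(\chi)$ be the least $m\geq m_0$ such that $\chi$ is trivial on $\fp^m\cO^+_\fp$.

\begin{definition}\label{d:family}
Fix a large integer $r$, and let $\chi$ be a character of $\Gamma$ for which every $m_\fp$ is large in terms of $r$. We put
$$\fq=\prod_{\fp\in S}\fp^{m_\fp-r},\qquad Q=N\fq,\qquad\Gamma_\fq=\bigoplus_{\fp\in S}\fq\cO^+_\fp.$$
We denote by $\cX=\cX(\chi)$ the set of characters of $\Gamma$ that agree with $\chi$ on $\Gamma_\fq$.
\end{definition}

The average of $\xi(\fa)$ over $\xi\in\cX$ is $\chi(\fa)$ if $\ell(\fa)\in\Gamma_\fq$, and $0$ otherwise.

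\begin{lemma}\label{l:root}
All $\xi\in\cX$ have the same conductor $\mathfrak f$, and $N\mathfrak f\asymp Q^2$. The representation $\pi\otimes\xi$ has conductor $\fn\mathfrak f^2$ and trivial Euler factors above $S$. There is a number $w=w(\cX)$ with $|w|=1$ such that
$$\varepsilon(1/2,\pi\otimes\xi)=w\,\xi(\fn)\qquad(\xi\in\cX).$$
\end{lemma}

\begin{proof}
Let $v\mid\fp\in S$ be a place of $K$, with ramification index $e_v$ over $K^+$. Near $1$, the map $K_v^\times\to\Gamma$ is the logarithm followed by a $K^+_\fp$-linear surjection $K_v\to K^+_\fp$. Hence $\chi_v$ has conductor exponent $a_v=e_vm_\fp+O(1)$, and $\xi_v/\chi_v$ has conductor exponent at most $a_v-r+O(1)$, with constants independent of $r$. This proves the first assertion.

Let $\psi$ be a global additive character, and take all $\varepsilon$-factors at $1/2$. For $v$ as above, stability under highly ramified twists (\cite[Prop.~3.8]{JL}, \cite[Lemme~4.16]{Del}) gives the assertions on conductors and Euler factors, and also
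$$\varepsilon(\pi_v\otimes\xi_v,\psi_v)=\omega_v(y)^{-1}\varepsilon(\xi_v,\psi_v)^2,$$
where $\xi_v(1+x)=\psi_v(yx)$ for $v(x)\geq a_v/2$. As $\xi$ varies in $\cX$, the element $y$ changes by a factor congruent to $1$ modulo the $(r-O(1))$-th power of the maximal ideal. So $\omega_v(y)$ is constant when $r$ is large.

At a finite place $v$ outside $S$, the quotient $\varepsilon(\pi_v\otimes\xi_v,\psi_v)/\varepsilon(\xi_v,\psi_v)^2$ is a constant times $\xi_v(\varpi_v)^{v(\fn)}$. At infinity it is constant. Finally $L(s,\xi)=L(s,\xi^c)=L(s,\xi^{-1})$, so the global root number of $\xi$ has square $1$. We conclude by multiplying over all places.
\end{proof}

\section{Hecke eigenvalues on thin lattices}

\subsection{A sieve bound along lines}

\begin{lemma}\label{l:sieve}
Let $C\geq1$ and $y\geq3$. Let $\beta,\gamma\in\cO$ be linearly independent over $K^+$, let $\fj$ be a non-zero ideal of $\cO$, and suppose that $\|\beta\|,\|\gamma\|,N\fj\leq y^C$. Define a multiplicative function $g$ on ideals by
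$$g(\fL^j)=j+1\quad(\fL\mid\fj),\qquad g(\fL^j)=|\lambda(\fL^j)|\quad(\fL\nmid\fj).$$
Put $\fd=(\beta,\gamma)$ and $\fa_x=(\beta+x\gamma)\fd^{-1}$. Then
$$\sum_{x\in\cO^+,\ \|x\|\leq y^{1/d}}g(\fa_x)\ll_C\frac y{(\log y)^{1/19}}.$$
\end{lemma}

\begin{proof}
We may suppose that $y$ is large. Note that $g\leq\tau$ and $N\fa_x\leq y^{O(1)}$. We write $\mathcal L$ for any quantity bounded by $(\log\log y)^{O(1)}$.

\emph{Local densities.} For an ideal $\fm\subset\cO$ put $\fm^+=\fm\cap\cO^+$. If $\fm$ divides some $\fa_x$, then $\fm$ is prime to $\gamma\fd^{-1}$. So the set of $x$ with $\fm\mid\fa_x$ is either empty or a single class modulo $\fm^+$. Put $\rho(\fm)=0$ or $\rho(\fm)=1/N\fm^+$ accordingly. If $N\fe\leq y$, a class modulo an ideal $\fe\subset\cO^+$ has
\begin{equation}\label{e:count}
c_0\,y/N\fe+O\bigl((y/N\fe)^{1-1/d}\bigr)
\end{equation}
points with $\|x\|\leq y^{1/d}$, where $c_0$ depends only on $K^+$.

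There are at most $2j+1$ ideals $\fm$ with $\fm^+=\fl^j$, and each has $\tau(\fm)\leq(j+1)^2$. Thus, for $B\geq0$ and $0\leq\eta\leq1/4$,
\begin{equation}\label{e:local}
\sum_{\fm\mid\fl^\infty}\tau(\fm)^B(N\fm^+)^{\eta-1}=1+O_B(N\fl^{\eta-1}).
\end{equation}

Call $\fl$ \emph{bad} if it ramifies in $K$ or is not prime to $2\fj\gamma(\beta\bar\gamma-\bar\beta\gamma)$, and \emph{good} otherwise. The product of the bad primes has norm $y^{O(1)}$. For any ideal $\fe$ of norm $y^{O(1)}$ we have $\prod_{\fl\mid\fe}(1+O(N\fl^{-1}))\leq\mathcal L$.

A common prime factor of $\fa_x$ and $\bar\fa_x$ divides
$$\bar\gamma(\beta+x\gamma)-\gamma(\bar\beta+x\bar\gamma)=\beta\bar\gamma-\bar\beta\gamma.$$
So a good inert prime never divides $\fa_x$. If $\fl=\fL\bar\fL$ is good and split, then $\fL\mid\fa_x$ and $\bar\fL\mid\fa_x$ define two distinct classes modulo $\fl$.

Fix a small $\epsilon>0$, and put $s=\epsilon\log\log y$ and $z=y^{1/s}$. Write $\fa_x=\fm_x\fr_x$, where $\fm_x$ is the part of $\fa_x$ above the primes $\fl$ with $N\fl\leq z$. The ideal $\fr_x$ has $O(s)$ prime factors, counted with multiplicity, so
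\begin{equation}\label{e:rough}
g(\fr_x)\leq(\log y)^{O(\epsilon)}.
\end{equation}

\emph{The terms with $N\fm_x^+\leq y^{1/2}$.} Fix $\fm$. If $\fm_x=\fm$, then $x$ lies in one class modulo $\fm^+$. It also avoids two classes modulo each good split $\fl\nmid\fm^+$ with $N\fl\leq z$. Since $z=y^{o(1)}$, Selberg's upper bound sieve and \eqref{e:count} bound the number of such $x$ by
$$\ll\rho(\fm)\,y\prod_\fl\Bigl(1-\frac2{N\fl}\Bigr)\ll\rho(\fm)\,\frac{y\,\mathcal L}{\log z}.$$
The last step uses that half of the primes split. By \eqref{e:local}, the description of the good primes, and Lemma \ref{l:mean},
$$\sum_\fm g(\fm)\rho(\fm)\ll\mathcal L\exp\Bigl(\sum_{N\fL\leq z}\frac{|\lambda(\fL)|}{N\fL}\Bigr)\ll\mathcal L\,(\log z)^{17/18}.$$
Together with \eqref{e:rough}, this shows that these terms contribute $\ll y\mathcal L(\log y)^{-1/18+O(\epsilon)}$. We fix $\epsilon$ so small that this is acceptable.

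\emph{The terms with $N\fm_x^+>y^{1/2}$.} Now $\fm_x$ has a divisor $\fm$ with $y^{1/4}<N\fm^+\leq y^{1/4}z$. Let $A$ be a large constant and $\eta=A/\log z$. By \eqref{e:count} and \eqref{e:local}, the number of such $x$ is
\begin{equation}\label{e:rankin}
\ll y^{1-\eta/4}\prod_{N\fl\leq z}\bigl(1+O(N\fl^{\eta-1})\bigr)\ll_Ay\,(\log y)^{-\epsilon A/4+O(1)}.
\end{equation}
The last $O(1)$ does not depend on $A$, because $\sum_{N\fl\leq z}(N\fl^\eta-1)/N\fl\ll_A1$.

We combine this with a crude second moment. Let $J\geq1$. An ideal $\fa$ is a product of at most $J$ primes and at most $2J$ ideals of norm $\leq N\fa^{1/J}$. By submultiplicativity of $\tau$, it has a divisor $\fm$ with $N\fm\leq N\fa^{1/J}$ and $\tau(\fa)\leq2^J\tau(\fm)^{2J}$. Taking $J$ large in terms of $C$, we obtain from \eqref{e:count} and \eqref{e:local}
$$\sum_x\tau(\fa_x)^2\ll y\sum_{N\fm\leq y}\tau(\fm)^{4J}\rho(\fm)\ll y(\log y)^{O(1)}.$$
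By Cauchy--Schwarz and \eqref{e:rankin} with $A$ large, these terms contribute $O(y/\log y)$.
\end{proof}

\subsection{The off-diagonal sum}

\begin{proposition}\label{p:off}
Fix an integral ideal $\fc$ prime to $S$. Call an integral ideal $\fa$ prime to $S$ \emph{off-diagonal} if $\ell(\fa)-\ell(\fc)$ is a non-zero element of $\Gamma_\fq$. Then
$$\sum_{\fa\ \mathrm{off\text{-}diagonal}}\frac{|\lambda(\fa)|}{N\fa^{1/2}}\Bigl(1+\frac{N\fa}{Q^2}\Bigr)^{-1}\ll(\log Q)^{-1/20}.$$
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a lattice.} We may fix the ideal class of $\fa$, and an integral ideal $\fb$ prime to $S$ in the inverse class. We divide the sum into ranges $Y^2\leq N\fa<4Y^2$, where $Y$ is a power of $2$. In such a range, Dirichlet's unit theorem lets us write $\fa\fb=(\alpha)$ with $\|\alpha\|\ll Y^{1/d}$.

The element $\alpha/\bar\alpha\in U$ satisfies $\delta^{-1}\log(\alpha/\bar\alpha)\in\ell(\fb\fc)+\Gamma_\fq$. Hence it is congruent modulo $\fq'$ to one of the finitely many $u\in U$ with $\delta^{-1}\log u=\ell(\fb\fc)$. Here $\fq'$ is $\fq$ divided by a fixed ideal supported on $S$. We fix $u$. Then $\alpha$ belongs to the $\cO^+$-module
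$$\Lambda=\{\alpha\in\fb:\alpha-u\bar\alpha\in\fq'\cO_\fp\text{ for all }\fp\in S\},$$
which contains $\fq'\fb$. Since $u\bar u=1$, the map $x\mapsto x-u\bar x$ has rank one over each $\cO^+_\fp$. This map does not depend on $\fq$, so $[\fb:\Lambda]\asymp Q$.

\emph{Step 2: a reduced basis.} Let $\gamma$ be a shortest non-zero vector of $\Lambda$, and let $\beta$ be a shortest vector outside $K^+\gamma$. Put $\mu_1=\|\gamma\|^d$ and $\mu_2=\|\beta\|^d$. Multiplying $\gamma$ and $\beta$ by a fixed $\Z$-basis of $\cO^+$ gives $2d$ independent vectors, whose lengths are comparable to the successive minima of $\Lambda$. By Minkowski's second theorem,
$$\mu_1\mu_2\asymp Q,\qquad\mu_1\ll Q^{1/2}.$$
The product of the lengths of these $2d$ vectors is comparable to the covolume of $\Lambda$. So they span a sublattice of index $t\ll1$, and they are almost orthogonal. Consequently
$$t\alpha=x\gamma+b\beta,\qquad x,b\in\cO^+,\quad\|x\|^d\leq y,\quad\|b\|^d\leq y',$$
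where $y$ and $y'$ are the same constant multiple of $Y/\mu_1$ and $Y/\mu_2$. In particular $y'\leq y$ and $yy'\ll Y^2/Q$.

\emph{Step 3: the terms with $b=0$.} Suppose that such a term exists. Then $\alpha/\bar\alpha=\gamma/\bar\gamma$. Write $(\bar\fb\bar\fc)^h=(\kappa)$ and $\theta=\gamma^h\kappa$. Then $\theta/\bar\theta\in U$ and
$$(h\delta)^{-1}\log(\theta/\bar\theta)=\ell(\fa)-\ell(\fc)\in\Gamma_\fq\smallsetminus\{0\}.$$
Fix $e\geq1$ such that $e$-th powers in $U$ lie in a subgroup on which the logarithm is an isometry. Then $\theta^e-\bar\theta^e$ is non-zero, and it is divisible by $\fq$ up to a fixed ideal. Taking norms gives $\mu_1\gg Q^\nu$ with $\nu=1/(he)$.

There are therefore $\ll y\ll YQ^{-\nu}$ terms with $b=0$. Since $|\lambda(\fa)|\ll_\epsilon Y^\epsilon$, their total contribution is
$$\ll\sum_YY^\epsilon Q^{-\nu}(1+Y/Q)^{-2}\ll Q^{-\nu/2}.$$

\emph{Step 4: the terms with $b\neq0$.} There are $\ll yy'\ll Y^2/Q$ of these. By the divisor bound, a single range contributes $\ll Y^\epsilon(Y/Q)(1+Y/Q)^{-2}$. The ranges with $Y\leq Q^{3/4}$ or $Y\geq Q^{5/4}$ thus contribute $O(Q^{-1/5})$ in total.

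Let $Q^{3/4}<Y<Q^{5/4}$, so that $y\gg Q^{1/4}$. Fix a value $b\neq0$ that occurs. We apply Lemma \ref{l:sieve} to $b\beta$, $\gamma$ and $\fj=(t\gamma)$, all of size $y^{O(1)}$. With $\fd=(b\beta,\gamma)$ we have $t\fb\fa=\fd\fa_x$. Both $\fb$ and $\fd$ divide $\gamma$, so $\fa$ and $\fa_x$ agree away from $\fj$. Hence
$$|\lambda(\fa)|\leq\tau(\fd)\,g(\fa_x).$$

We claim that $\fd$ divides $t\fb\cdot(b,\gamma)$. Above $S$, this holds because $\fd\mid t\fb\fa$ and $\fa$ is prime to $S$. Away from $S$, it holds because $\fd\mid(b,\gamma)(\beta,\gamma)$ and $t\fq'\fb\subset t\Lambda\subset(\beta,\gamma)$. It follows that $\tau(\fd)\ll\tau((b,\gamma))$. By \eqref{e:local},
$$\sum_{0<\|b\|^d\leq y'}\tau((b,\gamma))\ll y'\sum_{\fm\mid\gamma}\frac1{N\fm^+}\ll y'(\log\log Q)^{O(1)}.$$
Lemma \ref{l:sieve} now bounds the contribution of this range by
$$\ll\frac{yy'}{Y}\Bigl(1+\frac YQ\Bigr)^{-2}\frac{(\log\log Q)^{O(1)}}{(\log Q)^{1/19}}\ll\frac YQ\Bigl(1+\frac YQ\Bigr)^{-2}(\log Q)^{-1/20}.$$
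The sum of $(Y/Q)(1+Y/Q)^{-2}$ over all powers of $2$ is bounded, which finishes the proof.
\end{proof}

\section{The first moment}

\subsection{Asai series}\label{ss:asai}

For an integral ideal $\fc$ prime to $S$, put
$$D_\pi(s,\fc)=\sum_{\ell(\fa)=\ell(\fc)}\lambda(\fa)\,N\fa^{-s/2},$$
where $\fa$ runs over integral ideals prime to $S$. By \eqref{e:kernel}, the condition says that $\fa\fc^{-1}$ is fixed by complex conjugation. So $D_\pi(s,\fc)$ is an Euler product over the primes $\fl\notin S$ of $K^+$.

If only one prime $\fL$ lies above $\fl$, the local factor is $L(s/2,\pi_\fL)$. If $\fl=\fL\bar\fL$ splits and $j=\mathrm{ord}_\fL\fc-\mathrm{ord}_{\bar\fL}\fc\geq0$, the local factor is
\begin{equation}\label{e:split}
\sum_{i\geq0}\lambda(\fL^{i+j})\lambda(\bar\fL^i)\,N\fl^{-(i+j/2)s}.
\end{equation}

\begin{lemma}\label{l:asai}
The function $D_\pi(s,\fc)$ extends to $\mathrm{Re}\,s\geq3/4$, with polynomial growth and at most a simple pole at $s=1$. A pole can occur only if $\pi$ is conjugate self-dual. The function $D_\pi(s,\cO)$ does not have a zero at $s=1$.
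\end{lemma}

\begin{proof}
By temperedness, every local factor is holomorphic and bounded for $\mathrm{Re}\,s\geq3/4$. Let $a_1,a_2$ and $b_1,b_2$ be the parameters of the Euler factors of $\pi$ at $\fL$ and $\bar\fL$; some may be zero. For $j=0$ and $T=N\fl^{-s}$, the series \eqref{e:split} equals
$$(1-a_1a_2b_1b_2T^2)\prod_{i,i'}(1-a_ib_{i'}T)^{-1}.$$
So no local factor of $D_\pi(s,\cO)$ vanishes at $s=1$. At an inert prime where $\pi$ is unramified, the Asai factor is $(1-a_1T)^{-1}(1-a_2T)^{-1}(1-a_1a_2T^2)^{-1}$. Thus, up to finitely many Euler factors,
$$D_\pi(s,\fc)=\frac{L(s,\As\,\pi)}{L(2s,\omega|_{\A_{K^+}^\times})}.$$
The denominator is bounded away from $0$ for $\mathrm{Re}\,s\geq3/4$. By Theorem \ref{t:known}, the numerator is a product of standard $L$-functions of unitary cuspidal representations. It has polynomial growth and no zero on $\mathrm{Re}\,s=1$, and its poles lie on that line.

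Let $\eta_K$ be the quadratic character of $K/K^+$. Up to finitely many factors,
$$L(s,\pi\times\pi^c)=L(s,\As\,\pi)\,L(s,\As\,\pi\otimes\eta_K),$$
and the last factor has no zero on $\mathrm{Re}\,s=1$. So every pole of $L(s,\As\,\pi)$ is a pole of $L(s,\pi\times\pi^c)$. Since $\omega$ has finite order, such a pole lies at $s=1$, is simple, and forces $\pi^c\cong\widetilde\pi$.
\end{proof}

\subsection{The asymptotic formula}

For $\cX$ as in Definition \ref{d:family}, put
$$M(\fc)=\frac1{|\cX|}\sum_{\xi\in\cX}\overline{\xi(\fc)}\,L(1/2,\pi\otimes\xi).$$

\begin{theorem}\label{t:moment}
\begin{enumerate}
\item If $\pi$ is not conjugate self-dual, then for every fixed integral ideal $\fc$ prime to $S$,
$$M(\fc)=D_\pi(1,\fc)+w\,D_{\widetilde\pi}(1,\fn\bar\fc)+O\bigl((\log Q)^{-1/20}\bigr).$$
\item Suppose that $\pi$ is conjugate self-dual and $\chi$ is unobstructed. If $D_\pi(s,\cO)$ is holomorphic at $s=1$, then
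$$M(\cO)=2D_\pi(1,\cO)+O\bigl((\log Q)^{-1/20}\bigr).$$
Otherwise $M(\cO)=2\,\mathrm{Res}_{s=1}D_\pi(s,\cO)\,\log Q+O(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L_\infty(s)=\Gamma_\C(s+\frac{k-1}2)^{2d}$ be the common archimedean factor of the $\pi\otimes\xi$ and of their contragredients. Put
$$V(x)=\frac1{2\pi i}\int_{(2)}x^{-u}\,\frac{L_\infty(1/2+u)}{L_\infty(1/2)}\,\frac{du}u,$$
so that $V(x)\ll(1+x)^{-1}$. By Lemma \ref{l:root}, there is a number $X\asymp Q^2$, independent of $\xi\in\cX$, for which the approximate functional equation \cite[Thm.~5.3]{IK} reads
\begin{equation}\label{e:afe}
L(1/2,\pi\otimes\xi)=\sum_\fa\frac{\lambda(\fa)\xi(\fa)}{N\fa^{1/2}}V\Bigl(\frac{N\fa}X\Bigr)+w\,\xi(\fn)\sum_\fa\frac{\overline{\lambda(\fa)\xi(\fa)}}{N\fa^{1/2}}V\Bigl(\frac{N\fa}X\Bigr).
\end{equation}
Both sums run over ideals prime to $S$.

Multiply by $\overline{\xi(\fc)}=\xi(\bar\fc)$ and average over $\cX$. In the first sum, only the ideals with $\ell(\fa)-\ell(\fc)\in\Gamma_\fq$ remain, and each carries the factor $\chi(\fa\fc^{-1})$. The off-diagonal ones contribute $O((\log Q)^{-1/20})$ by Proposition \ref{p:off}. For the others $\chi(\fa\fc^{-1})=1$, and they contribute
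$$\frac1{2\pi i}\int_{(2)}D_\pi(1+2u,\fc)\,X^u\,\frac{L_\infty(1/2+u)}{L_\infty(1/2)}\,\frac{du}u.$$
By Lemma \ref{l:asai} we may move the contour to $\mathrm{Re}\,u=-1/8$. If $D_\pi(s,\fc)$ has no pole, the integral equals $D_\pi(1,\fc)+O(X^{-1/8})$. If it has a pole with residue $R$, the integral equals $\frac12R\log X+O(1)$.

The second sum is treated in the same way, with $\widetilde\pi$ and $\fn\bar\fc$ in place of $\pi$ and $\fc$. This proves (1).

In case (2) we have $\fn=\bar\fn$, so $\xi(\fn)=1$ and $w=\varepsilon(1/2,\pi\otimes\chi)=1$. Moreover $\overline{\lambda(\fa)\xi(\fa)}=\lambda(\bar\fa)\xi(\bar\fa)$, so the two sums in \eqref{e:afe} are equal. The result follows from the evaluation of the first.
\end{proof}

\section{Non-vanishing}\label{s:nonvanishing}

\subsection{Separating the main terms}

The next lemma is a form of strong multiplicity one for the series $D_\pi$.

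\begin{lemma}\label{l:smo}
Suppose that $\pi$ is not conjugate self-dual. There is no $w\in\C$ such that
$$D_\pi(1,\fc)+w\,D_{\widetilde\pi}(1,\fn\bar\fc)=0$$
for all integral ideals $\fc$ prime to $S$.
\end{lemma}

\begin{proof}
Suppose that such a $w$ exists. By Lemma \ref{l:asai}, $A=D_\pi(1,\cO)$ is non-zero. Taking $\fc=\cO$ gives $wD_{\widetilde\pi}(1,\fn)=-A$.

Let $\fl=\fL\bar\fL$ be a split prime outside $S$ and prime to $\fn$. Replacing $\fc=\cO$ by $\fc=\fL$ changes only the Euler factors at $\fl$. By \eqref{e:split} and temperedness,
\begin{align*}
D_\pi(1,\fL)&=A\,N\fL^{-1/2}\bigl(\lambda(\fL)+O(N\fL^{-1})\bigr),\\
w\,D_{\widetilde\pi}(1,\fn\bar\fL)&=-A\,N\fL^{-1/2}\bigl(\overline{\lambda(\bar\fL)}+O(N\fL^{-1})\bigr).
\end{align*}
Hence $\lambda(\fL)-\overline{\lambda(\bar\fL)}=O(N\fL^{-1})$. All but finitely many primes of $K$ of degree one lie above split primes. Therefore
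$$\sum_\fL\bigl|\lambda(\fL)-\overline{\lambda(\bar\fL)}\bigr|^2N\fL^{-s}$$
stays bounded as $s\to1^+$. On the other hand, $\overline{\lambda(\bar\fL)}$ is the Hecke eigenvalue of $\widetilde\pi^c$, which is not isomorphic to $\pi$. By Theorem \ref{t:known}(4), the sum equals $2\log\frac1{s-1}+O(1)$. This is a contradiction.
\end{proof}

\subsection{Results}

\begin{proposition}\label{p:family}
Let $S$ be any non-empty finite set of primes of $K^+$, and fix a sufficiently large $r$. If $\chi$ is an unobstructed character of $\Gamma$ and every $m_\fp(\chi)$ is sufficiently large, then $L(1/2,\pi\otimes\xi)\neq0$ for some $\xi\in\cX(\chi)$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of unobstructed characters, with every $m_\fp\to\infty$, along which $M(\fc)=0$ for all $\fc$. If $\pi$ is conjugate self-dual, this contradicts Theorem \ref{t:moment}(2) and Lemma \ref{l:asai}. If it is not, pass to a subsequence along which $w(\cX)$ converges. Taking the limit in Theorem \ref{t:moment}(1) for each fixed $\fc$, we contradict Lemma \ref{l:smo}.
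\end{proof}

\begin{proof}[Proof of Theorem \ref{t:anyS}]
Write $\chi=\chi_0\chi_1$ according to $G_S\cong\Delta\times\Gamma$. There are finitely many possibilities for $\chi_0$. Apply Proposition \ref{p:family} to $\pi\otimes\chi_0$ and $\chi_1$, obtaining $\xi_1\in\cX(\chi_1)$. By Lemma \ref{l:root}, the character $\xi=\chi_0\xi_1$ has the same conductor as $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Under the hypothesis on $S$ we have $\Gamma=\prod_{\fp\in S}\Gamma_\fp$ with $\Gamma_\fp\cong\Z_p$, and the characters of $\Gamma_\fp$ are unramified outside $\fp$.

Suppose that $L(1/2,\pi\otimes\chi)=0$ for an infinite sequence of distinct unobstructed characters $\chi=\chi_0\prod_\fp\chi_\fp$. After passing to a subsequence, $\chi_0$ is constant, and each $\chi_\fp$ is either constant or of order tending to infinity. We absorb the constant factors into $\pi$ and remove the corresponding primes from $S$. The set $S$ remains non-empty, $\chi$ is now a character of $\Gamma$, and $m_\fp(\chi)\to\infty$ for every $\fp\in S$.

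The cyclotomic character of $\mathrm{Aut}(\C/\Q(\pi))$ has open image in $\prod_{\fp\in S}\Z_p^\times$. Choose $r$ so large that this image contains $\prod(1+p^r\Z_p)$ and that Proposition \ref{p:family} applies. Since each $\Gamma_\fp$ is procyclic,
$$\cX(\chi)=\Bigl\{\chi^u:u\in\prod_{\fp\in S}(1+p^r\Z_p)\Bigr\}.$$
So every element of $\cX(\chi)$ is a conjugate of $\chi$ over $\Q(\pi)$. By Theorem \ref{t:known}(2), $L(1/2,\pi\otimes\xi)=0$ for all $\xi\in\cX(\chi)$. This contradicts Proposition \ref{p:family}.
\end{proof}

\subsection{Elliptic curves}

\begin{proof}[Proof of Corollary \ref{c:elliptic}]
The representation $\pi$ attached to $E$ is cuspidal, of parallel weight $2$ and self-dual. By Faltings' isogeny theorem, $\pi^c\not\cong\pi$. So no character is obstructed, and Theorem \ref{t:main} applies.
\end{proof}

Under the Birch and Swinnerton-Dyer conjecture, Corollary \ref{c:elliptic} says that $E$ has bounded rank in every anticyclotomic $\Z_p$-extension of $K$. For curves defined over $\Q$ there is an unconditional consequence.

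\begin{corollary}
Let $K$ be imaginary quadratic, let $E/\Q$ be an elliptic curve without complex multiplication, and let $\psi$ be a Hecke character of $K$ of finite order with $\psi\psi^c\neq1$. Let $S$ be a finite set of primes. Suppose that the conductor of $E$ is prime to $S$, to the discriminant of $K$ and to the conductor of $\psi$. Then the $\psi\chi$-component of $E(K^{\mathrm{ab}})\otimes\C$ is zero for all but finitely many ring class characters $\chi$ unramified outside $S$.
\end{corollary}

\begin{proof}
Let $\pi$ be the twist by $\psi$ of the base change of $E$ to $K$. This base change is cuspidal and has no self-twist, so $\pi$ is not conjugate self-dual. For all but finitely many $\chi$, the odd Artin representation $\varrho=\mathrm{Ind}_K^\Q(\psi\chi)$ is irreducible, and $L(E,\varrho,1)\neq0$ by Theorem \ref{t:main}. Bertolini, Darmon and Rotger \cite[Thm.~A]{BDR} proved that the $\varrho$-part of the Mordell--Weil group vanishes whenever $\varrho$ is odd, irreducible and two-dimensional, has conductor prime to that of $E$, and satisfies $L(E,\varrho,1)\neq0$.
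\end{proof}

Our method depends on the root numbers in Lemma \ref{l:root} containing no Gauss sums. For cyclotomic twists they contain a power of a Gauss sum, and the second sum in \eqref{e:afe} is no longer supported on a lattice after averaging. We therefore leave the following problem open.

\begin{question}
Let $E$ be a modular elliptic curve over a quadratic field $K$. Is $L(E/K,\chi,1)$ non-zero for all but finitely many characters $\chi$ of the cyclotomic $\Z_p$-extension of $K$?
\end{question}

\end{document}
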